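\documentclass{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tabularx}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\G}{\mathscr{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\flip}{\mathsf{flip}}
\newcommand{\signal}{\mathsf{signal}}
\newcommand{\problem}[2]{%
  \par\smallskip\begin{tabularx}{0.93\textwidth}{lX}
    \textnormal{\textbf{Input:}} & #1\\
    \textnormal{\textbf{Question:}} & #2
  \end{tabularx}\par\smallskip\noindent}

\title{An Adian--Rabin Theorem for Automaton Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

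\begin{document}
\maketitle

\begin{abstract}
We prove that, for every automaton group $H$, no algorithm separates the invertible automata that generate a finite group from those that generate a group containing $H$. Hence every Markov property that survives direct products with finite groups is undecidable for automaton groups. Examples are amenability, linearity, hyperbolicity, virtual solvability, the Haagerup property and finiteness. Already over three letters, finite $2$-groups cannot be separated from groups with a non-abelian free subgroup, so nilpotency and solvability are undecidable as well.
\end{abstract}

\section{Introduction}

Groups generated by invertible finite automata range from the very tame to the very wild. They include all finite groups and Grigorchuk's infinite torsion group of intermediate growth, and their subgroups include free groups and $\mathrm{SL}_n(\Z)$ \cite{nekrashevych,brunner}. Each of them is specified by a finite transition table, so one may ask which properties of the group an algorithm can read off this table. The best-known instance is the finiteness problem of Grigorchuk, Nekrashevych and Sushchanskii \cite[7.2(b)]{gns}.

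For finite presentations, the corresponding question has a uniform answer. A property is \emph{Markov} for a class of groups if some member of the class has it and some member embeds into no member that has it. Adian \cite{adian} and Rabin \cite{rabin} showed that no Markov property of finitely presented groups is decidable. Their proofs rest on an undecidable word problem. Automaton groups have a uniformly decidable word problem, and the literal analogue of the theorem fails for them: one can decide whether the group is trivial, abelian, or nilpotent of a given class.

Further positive results concern bounded activity in the sense of Sidki \cite{sidki}. Such groups are always amenable \cite{bkn}, and Bondarenko and W\"achter \cite{bw} showed how to decide whether they are finite. D'Angeli, Rodaro and W\"achter \cite{drw} extended this algorithm to semigroups whose activity is bounded relative to a finite subsemigroup; see also \cite{bartholdi} for orbits of bounded automata. On the negative side, the conjugacy and isomorphism problems \cite{sunic} and the order problem \cite{gillibert2,bm} are undecidable for automaton groups. So is finiteness for automaton semigroups \cite{gillibert1} and for groups of asynchronous automata \cite{belk}. We know of no published result that settles amenability, solvability, nilpotency or linearity for general automaton groups. A basic obstacle is that \emph{every} state is a generator. If an automaton is built to start acting like some group $H$ once a computation has succeeded, then the states for $H$ are there whether the computation succeeds or not.

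We show that the Adian--Rabin theorem nevertheless holds for automaton groups, with finite groups in the role of the trivial group. From an automaton group $H$ and a Turing machine $M$, we compute an automaton whose group is finite if $M$ accepts and contains $H$ if $M$ rejects (Theorem~\ref{thm:main}). Consequently, a Markov property is undecidable as soon as it is stable under direct products with finite groups (Corollary~\ref{cor:markov}). In particular, a subgroup-closed class containing all finite groups is decidable only if it contains every automaton group. The decidable examples above show that some condition on finite groups is needed. For a free group $H$, we can also make the finite group a $2$-group and the alphabet of size three (Theorem~\ref{thm:three}).

Finiteness is the simplest special case, but the content of the theorem is that $H$ can be prescribed. An undecidability proof for finiteness need not say anything about amenability, for instance. Delacourt and Ollinger \cite{delacourt} proposed to attack finiteness through one-way cellular automata, and the groups arising in that way are all amenable \cite{silva}.

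The proof has three parts. In Section~\ref{sec:triangular}, we embed $H$ into a group generated by two automata, each of which generates a finite group by itself. This removes the obstacle just described. In Section~\ref{sec:programs}, we build a reversible one-way cellular automaton with an additional signal bit. If $M$ accepts, it has finite order and none of its powers changes only the signal. If $M$ rejects, some power does change only the signal on some input. In Section~\ref{sec:main}, we let the two halves of $H$ act under opposite values of the signal. They can then cooperate on long words in the rejecting case but not in the accepting one.

Several of the tools are well known. Self-simulation goes back to G\'acs \cite{gacs}, and we use it in the manner of Durand, Romashchenko and Shen \cite{drs}. Undoing a computation after using its result is due to Bennett \cite{bennett}. Computing with registers of unknown content appears in \cite{benor,barenco,buhrman}, and W\"achter and Wei\ss{} \cite{ww} used commutators as conjunctions in automaton groups. For reversible cellular automata with two-way information flow, Kari and Ollinger \cite{kari} proved periodicity undecidable; we do not use that result.

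We do not settle the binary alphabet. There, every infinite automaton group is transitive on the words of each length \cite[Lemma~3]{classification}, whereas our construction needs parts of the input that no state can change.

\section{Preliminaries}

\paragraph{Automata.}
An \emph{automaton} $\mathcal T=(Q,\Sigma,\delta)$ is a finite, deterministic and complete letter-to-letter transducer in which every state permutes the alphabet $\Sigma$. As in \cite{drw}, we write $q\circ u$ for the output and $q\cdot u$ for the state reached when $u\in\Sigma^*$ is read from $q$. The maps $u\mapsto q\circ u$ generate the \emph{automaton group} $\G(\mathcal T)$. Products of maps are applied from right to left. An automaton for the direct product of two automaton groups is obtained by letting each act on one component of the product alphabet.

\paragraph{Transformations, Sections and Truncations.}
A \emph{transformation} of $\Sigma^*$ is a bijection $g$ that preserves lengths and prefixes. Its \emph{section} $g\cdot u$ is defined by $g\circ uv=(g\circ u)((g\cdot u)\circ v)$. It is \emph{finite-state} if it has finitely many sections, which then form an automaton. The \emph{truncation} $g^{[n]}$ applies $g$ to the first $n$ letters of a word and copies the rest. For each $n$, the map $g\mapsto g^{[n]}$ is a homomorphism. A function from $\Sigma^*$ to a finite set is \emph{regular} if its fibres are regular languages.

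\paragraph{Finite Quotients.}
Subgroups of finite index in finitely generated groups are finitely generated. Moreover, a finitely generated group has only finitely many homomorphisms to a given finite group, which gives the following.

\begin{fact}\label{fct:kernels}
Let $G$ be finitely generated and $F$ be finite. The common kernel of any family of homomorphisms $G\to F$ has finite index. In particular, a finitely generated permutation group whose orbits have bounded size is finite.
\end{fact}

\paragraph{Turing Machines.}
Our machines are deterministic and have one tape, and $|M|$ is the length of the code of $M$. When no input is mentioned, accepting and rejecting refer to the empty input. We use the standard pair of recursively inseparable sets (see \cite[\S7.7]{rogers}).

\begin{fact}\label{fct:inseparable}
No decidable set contains all accepting machines and no rejecting machine.
\end{fact}

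\section{Triangular Transformations}\label{sec:triangular}

\begin{definition}
Let $\Pi$ be a partition of $\Sigma$. A transformation $g$ is \emph{$\Pi$-triangular} if, for every $u\in\Sigma^*$, the permutation of $\Sigma$ induced by $g\cdot u$ maps every class of $\Pi$ to itself and depends only on the sequence of classes of the letters of $u$. A transformation is \emph{triangular} if this holds for some $\Pi$. An automaton is \emph{triangular} if all its states are $\Pi$-triangular for a common $\Pi$.
\end{definition}

Products, inverses, sections and truncations of $\Pi$-triangular transformations are $\Pi$-triangular. On the words with a given sequence of classes, such transformations permute every letter independently of the others. So a triangular automaton generates a finite group by Fact~\ref{fct:kernels}. Typically, the letters have several components and one component is changed depending on the others. Two different partitions already give large groups.

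\begin{example}[Elementary Matrices]\label{ex:free}
Read a word over $\F_2^2$ as a pair $(x,y)$ of truncated power series in a variable $T$. The sections of
\[
(x,y)\mapsto(x,y+Tx)\quad\text{and}\quad(x,y)\mapsto(x,y+T^2x)
\]
form a triangular automaton, and those of $(x,y)\mapsto(x+Ty,y)$ form another. The first two maps generate $(\Z/2)^2$. The non-trivial elements of this group send pairs of polynomials with $\deg x>\deg y$ to pairs with $\deg y>\deg x$, and the third map does the opposite. By the ping-pong lemma, the three maps generate $(\Z/2)^2*\Z/2$, which contains a non-abelian free group.
\end{example}

In fact, every automaton group can be assembled from triangular pieces. The idea is to write the run of the automaton on an auxiliary track, to change the letters according to that track, and to erase the run again. This works only as long as the track is initially zero. For an embedding, we also have to undo everything that happens from its first non-zero entry on.

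\begin{proposition}\label{prop:factor}
From an automaton $\mathcal H=(Q,X,\delta)$, one can compute an alphabet $Y$, a faithful action $h\mapsto\tilde h$ of $\G(\mathcal H)$ by transformations of $Y^*$ and, for every $q\in Q$, a factorization of $\tilde q$ into finite-state triangular transformations.
\end{proposition}

\begin{proof}
Choose a finite $\F_2$-vector space $Z$ with $|Z|\geq4$ and $|Z|>|Q|$, and identify $Q$ with a subset of $Z\setminus\{0\}$. For $z\in Q$, let $\pi_z$ be the permutation of $X$ induced by the state $z$. For all other $z\in Z$, let $\pi_z$ be the identity.

Put $Y=X\times Z\times\F_2$ and write $(x_j,z_j,\kappa_j)$ for the $j$-th letter of a word. Let $e$ be the least index with $z_e\neq0$, or $e=\infty$ if there is none. The transformation $\tilde h$ applies $h$ to the word formed by the $x_j$ with $j<e$ and changes nothing else. This is a faithful action.

For a regular function $f\colon X^*\to Z$, let $A_f$ add $f(x_1\dots x_{j-1})$ to $z_j$ for all $j$, and let $V_f$ do so only for $j>e$. Then $A_f$ is finite-state and triangular. We claim that $V_f$ is a product of such transformations.

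Using a basis of $Z$, we may assume that $f(u)=f_0(u)b$ for some $b\in Z$ and a regular function $f_0\colon X^*\to\F_2$. Then $V_f$ is the product, over all $a\neq0$, of the transformations $V_{a,b}$ that act like $V_f$ if $z_e=a$ and trivially otherwise. Since $V_{a,b+b'}=V_{a,b}V_{a,b'}$ and $|Z|\geq4$, it suffices to treat $b\notin\{0,a\}$. Choose a linear form $\varphi$ with $\varphi(a)=1$ and $\varphi(b)=0$. Let $U$ be given by
\[
z_j\longmapsto z_j+f_0(x_1\dots x_{j-1})\Bigl(\sum_{i<j}\kappa_i\,\varphi(z_i)\Bigr)b,
\]
and let $K$ complement $\kappa_e$ if $z_e=a$. Both are finite-state. The map $U$ is triangular for the partition that identifies $z$ with $z+b$, and $K$ is triangular for the partition that ignores $\kappa$. The sum vanishes for $j\leq e$, so $U$ preserves $e$ and $z_e$. It also preserves every $\varphi(z_i)$. Thus, in $(UK)^2$, the two applications of $K$ cancel, and the two sums used by $U$ differ exactly when $z_e=a$ and $j>e$. Hence $(UK)^2=V_{a,b}$, which proves the claim.

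Now fix $q\in Q$ and consider the regular functions $s(u)=q\cdot u$ and $s'(u)=q\cdot(q^{-1}\circ u)$. They satisfy $s'(q\circ u)=s(u)$. Let $B$ be the triangular transformation that replaces every $x_j$ by $\pi_{z_j}(x_j)$. With $s_j=s(x_1\dots x_{j-1})$, the first two components of a word evolve as follows:
\[
\begin{array}{l|lll}
 & j<e & j=e & j>e\\\hline
\text{initially} & (x_j,0) & (x_e,z_e) & (x_j,z_j)\\
\text{after $V_s$, then $A_s$} & (x_j,s_j) & (x_e,z_e+s_e) & (x_j,z_j)\\
\text{after $B$} & (\pi_{s_j}(x_j),s_j) & (\pi_{z_e+s_e}(x_e),z_e+s_e) & (\pi_{z_j}(x_j),z_j)\\
\text{after $A_{s'}$, then $V_{s'}$} & (\pi_{s_j}(x_j),0) & (\pi_{z_e+s_e}(x_e),z_e) & (\pi_{z_j}(x_j),z_j)
\end{array}
\]
For the last row, observe that the letters before $e$ now carry the output of $q$. So $A_{s'}$ adds $s_j$ for all $j\leq e$. This makes $e$ the first non-zero position again, and $V_{s'}$ cancels the effect of $A_{s'}$ beyond it.

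To obtain $\tilde q$, it remains to apply $\pi_{z_e+s_e}^{-1}$ at position $e$ and $\pi_{z_j}^{-1}$ at all $j>e$, where $s_e$ is recovered by $s'$ from the letters before $e$. This transformation is finite-state and fixes all letters with $z=0$. It is triangular for the partition in which these letters are singletons and the other letters are grouped by $(z,\kappa)$.
\end{proof}

Next, we reduce to two partitions. Later, the two resulting automata will stop working at different places of the input, so we need the factorization to withstand independent truncations.

\begin{proposition}\label{prop:two}
From an automaton $\mathcal H$, one can compute triangular automata $\mathcal L_0$ and $\mathcal L_1$ over a common alphabet $\Delta$, a faithful action $h\mapsto\hat h$ of $\G(\mathcal H)$ by transformations of $\Delta^*$ and, for every state $q$ of $\mathcal H$, a word $W_q$ in the states of $\mathcal L_0$ and $\mathcal L_1$ with the following property. For all $n_0,n_1\geq0$, replacing every state $\lambda$ of $\mathcal L_i$ by $\lambda^{[n_i]}$ turns $W_q$ into $\hat q^{\,[\min(n_0,n_1)]}$.
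\end{proposition}

\begin{proof}
Take $Y$ from Proposition~\ref{prop:factor} and put $\Delta=Y\times\F_2$, with letters $(y_j,\beta_j)$. Let $\hat h$ act as $\tilde h$ on the first component and trivially on the second. As truncation is a homomorphism, it suffices to find a word with the stated property for each finite-state $\Pi$-triangular transformation $g$ of $Y^*$.

Fix a sequence of transpositions within classes of $\Pi$ such that every class-preserving permutation is the product of a subsequence, and choose one subsequence for each permutation. This writes $g$ as a product of transformations $\Gamma$ of the following form: apply a fixed transposition $\pi$ within a class to $y_j$ if $f(y_1\dots y_{j-1})=1$. Here $f\colon Y^*\to\F_2$ is regular and depends only on the classes of the letters.

Let $T_f$ add $f(y_1\dots y_{j-1})$ to every $\beta_j$, and let $C_\pi$ apply $\pi$ to every $y_j$ with $\beta_j=1$. Neither changes the values of $f$, even when truncated. Therefore
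\[
\bigl(T_f^{[n_0]}C_\pi^{[n_1]}\bigr)^2=\Gamma^{[\min(n_0,n_1)]},
\]
with all $\beta_j$ restored. Indeed, at a position $j\leq\min(n_0,n_1)$, the transposition is applied once if $f$ has the value $1$, and an even number of times otherwise. At a later position, at most one of the two factors acts, and it acts twice in the same way.

Let $\mathcal L_0$ consist of the sections of all the $T_f$ that occur. It is triangular for the partition by the first component. Let $\mathcal L_1$ consist of the $C_\pi$ that occur. It is triangular for the partition by the second component.
\end{proof}

\section{Periodic Programs}\label{sec:programs}

We describe our cellular automata as sequences of reversible gates. For a finite interval $I\subseteq\Z$, let $\Omega_I=\{0,1\}^I\times\{0,1\}$. In an element $(x,\sigma)$, we call the $x_i$ the \emph{wires} and $\sigma$ the \emph{signal}. A \emph{literal} is a pair $(i,b)\in\Z\times\{0,1\}$. It is true if $i\in I$ and $x_i=b$; thus literals outside $I$ are false.

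\begin{definition}
A \emph{gate} $\langle t,o,\ell\rangle$ consists of a position $t\in\Z$, an operation $o\in\{\flip,\signal\}$ and a list $\ell$ of literals at distinct positions less than $t$. If $t\in I$ and all literals are true, it complements $x_t$ (for $\flip$) or $\sigma$ (for $\signal$). Otherwise it does nothing. There is also an \emph{idle} gate, which never does anything.

A \emph{program} of period $N$ is a finite sequence of gates, each with all its literals at distance less than $N$ from its position. It acts on $\Omega_I$ by executing the gates in turn, each together with all its translates by multiples of $N$.
\end{definition}

The translates of a gate involve disjoint sets of wires and commute. So each step is an involution, and the reversed program is the inverse. Every program commutes with complementing the signal.

\begin{definition}
A program $P$ is \emph{loud} if $P^\nu(x,0)=(x,1)$ for some $I$, some $x\in\{0,1\}^I$ and some $\nu\geq1$. It is \emph{silent} if it is not loud and there is an $m\geq1$ such that $P^m$ is the identity on every $\Omega_I$.
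\end{definition}

Our goal in this section is to turn accepting machines into silent programs and rejecting machines into loud ones.

\subsection{Local Gates}

Let $m<t$. Let $\ell$ be a non-empty list of literals at positions less than $m$, and let $\ell'$ be a list at other positions, all less than $t$ and different from $m$. Then, on every $\Omega_I$,
\begin{equation}\label{eq:toggle}
\bigl(\langle m,\flip,\ell\rangle\,\langle t,o,(m,1)\ell'\rangle\bigr)^2=\langle t,o,\ell\ell'\rangle .
\end{equation}
To see this, first let $m\in I$. If $\ell$ is true, the second gate sees each value of $x_m$ exactly once. If $\ell$ is false, it does the same thing twice. In both cases $x_m$ is restored. If $m\notin I$, the left side is trivial. So is the right side, because the interval $I$ cannot contain both $t$ and a position of $\ell$.

A gate at position $t$ is \emph{local} if its literals are $(t-1,b_1),\dots,(t-r,b_r)$ with $0\leq r\leq2$. Its \emph{type} is then $\theta=(o,b_1,\dots,b_r)$. There are $14$ types.

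We will consider families of programs that depend on a number $k$ and on further data of size at most $k$. Such a family is \emph{explicit} if periods and lengths are $2^{O(k)}$ and the following can be computed in time polynomial in $k$: the period, the length and, for $i$ and $j$ given in binary, the position, operation, number of literals and $j$-th literal of the $i$-th gate. The bounds must not depend on the further data.

\begin{proposition}\label{prop:local}
For every program $R$ of period $N\geq2$, there is a program $\bar R$ of period $L=2N^2$ that consists of local and idle gates and acts on every $\Omega_J$ as follows. It runs $R$ on the signal and the wires $2Ni\in J$, renamed $i$, and it leaves all other wires unchanged. If $R$ ranges over an explicit family, so does $\bar R$.
\end{proposition}

\begin{proof}
Multiply all positions in $R$ by $2N$. This gives the required action, and it remains to make the gates local. We use two rules.

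A non-local gate $\langle t,o,\ell\rangle$ with at least two literals is replaced by
\[
\Bigl(\langle t-1,\flip,\ell_1\rangle\,\bigl(\langle t-2,\flip,\ell_2\rangle\,\langle t,o,(t-1,1)(t-2,1)\rangle\bigr)^2\Bigr)^2,
\]
where $\ell=\ell_1\ell_2$ is split as evenly as possible. By two applications of \eqref{eq:toggle}, this is correct if all literals of $\ell$ lie to the left of $t-2$. That is always so. An original gate has fewer than $N$ literals, all at distance at least $2N$ from its position. Its list is halved at most $\lceil\log_2N\rceil<N$ times, and each halving moves the position at most two places to the left.

A gate at $t$ whose only literal is at $i<t-1$ is replaced by the left side of \eqref{eq:toggle} with $m=\lfloor(i+t)/2\rfloor$ and empty $\ell'$. This halves the distance, up to rounding.

All new gates stay between the leftmost literal and the position of the original gate. The translates of this window by multiples of $L$ are disjoint, so the replacements are also valid for programs.

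Apply the rules in rounds, keeping local and idle gates, and pad with idle gates so that each round replaces every gate by exactly ten. After $d=2\lceil\log_2L\rceil$ rounds, only local and idle gates remain. In an explicit family, $d=O(k)$, so the length grows by a factor $10^d=2^{O(k)}$. A gate of $\bar R$ is specified by a gate of $R$ and $d$ decimal digits, and we compute it by following the digits. At each stage, the current list of literals is either an interval of the original list, stored by its two ends, or has length at most two. So this takes polynomial time.
\end{proof}

\subsection{A Self-Simulating Family}

\paragraph{Idea of the construction.}
We build programs $P_k$ such that $P_k$ simulates $P_{k+1}$ as long as $M$ has not halted within $k$ steps. The wires of $P_k$ are grouped into cells. A cell stores one wire of $\bar P_{k+1}$, the address of that wire, and a clock that says which gate of $\bar P_{k+1}$ comes next. The simulated program is much larger than a cell, but it is explicit, so a cell has enough room to compute the next gate. We have no control over the initial contents of the cells. Wherever these are inconsistent, the simulation treats the place as the end of an interval. This is why we let programs act on all finite intervals.

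\paragraph{The Cells.}
We first define a program $P(E,M,k)$ for arbitrary machines $E$ and $M$ and $k\geq|E|+|M|$. Later, $E$ will be the machine that computes the next gate. Put $n=k^2$. A \emph{cell} consists of the following wires, from left to right:
\[
\underbrace{\text{guard}}_{1}\quad\underbrace{\text{clock}}_{n}\quad\underbrace{\text{address}}_{n}\quad\text{workspace}\quad\underbrace{\text{switch}}_{1}\quad\underbrace{\text{value}}_{1}.
\]
Clock and address are binary numbers with the least significant bit on the left. Together they form the \emph{header}. The cells tile $\Z$, with cell $0$ starting at wire $0$. The period is the length of three cells.

The workspace holds the usual tableau for $2^k$ steps of $E$ on a cyclic tape of $2^{k+2}$ squares. It has a wire $(\tau,i,\gamma)$ for each time $0\leq\tau\leq2^k$, square $i$ and tableau symbol $\gamma$ (a tape symbol, possibly with a state). Earlier times lie further left. We agree that halting configurations are repeated and that acceptance means halting with a designated tableau symbol on square $0$. Acceptance is thus recorded by one wire of the last row, the \emph{answer}.

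\paragraph{The Gates.}
Fix a type $\theta=(o,b_1,\dots,b_r)$ and a cell $j\in\{0,1,2\}$. The following sequence $C$ of $\flip$ gates fills in the tableau of cell $j$. The input of the simulated run is a standard encoding of $(E,M,k,\theta)$, with $k$ in unary, followed by the headers of the cells $j-r,\dots,j$. It has length $O(k^2)$; for the finitely many $k$ where this may exceed $2^k$, we cut it off. Row $0$ is written by gates with no literal (for constant squares) or one literal (for header bits). Then, for each time $\tau<2^k$ in increasing order, each square $i$ and each triple of symbols, there is one gate. It tests that the three wires for this triple at time $\tau$ and squares $i-1,i,i+1$ are $1$, and it flips the wire of the resulting symbol at time $\tau+1$ and square $i$. If all these cells lie in $I$ and the workspace is initially zero, the answer becomes $1$ exactly if $E$ accepts within $2^k$ steps.

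Let $S$ be the gate that flips the switch of cell $j$ if the guards and workspaces of the cells $j-r,\dots,j$ are zero. Let $O$ be the gate with operation $o$ at the value wire of cell $j$ whose literals say that the switch and the answer of cell $j$ are $1$ and that cell $j-i$ has value $b_i$ for $1\leq i\leq r$. The \emph{routine} for $(\theta,j)$ executes
\[
S,\ C,\ O,\ C^{-1},\ S,\ C,\ O,\ C^{-1}.
\]

The program $P(E,M,k)$ executes the $14\cdot3$ routines in a fixed order and then increments the three clocks modulo $2^n$. For the increment, it goes through the bits from the most to the least significant and flips each one if all less significant bits are $1$. The whole program is a bounded number of nested loops whose ranges are $2^{O(k)}$ and computable in polynomial time. The same holds for each list of literals. A given gate or literal is therefore found by arithmetic on $O(k)$-bit numbers and a look at the input encoding or the transition table of $E$. So the family is explicit, uniformly in $E$ and $M$. Note that this does not require running $E$.

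\begin{fact}\label{fct:routine}
On $\Omega_I$, the routine for $(\theta,j)$ performs $o$ at the value wire of a cell $j'\equiv j\pmod 3$ if and only if
\begin{enumerate}
\item the cells $j'-r,\dots,j'$ lie in $I$ and have zero guards and workspaces,
\item $E$ accepts the corresponding input within $2^k$ steps, and
\item cell $j'-i$ has value $b_i$ for $1\leq i\leq r$.
\end{enumerate}
It has no other effect.
\end{fact}

\begin{proof}
The translates of the routine involve disjoint triples of cells, so we may consider $j'=j$ alone. The sequence $C$ changes only the workspace and reads no switch or value. Hence $C,O,C^{-1}$ restores the workspace, whatever $I$ and the initial contents are. Its only effect is to perform $o$ if the switch is $1$ and a further condition holds. That condition requires the value wire of cell $j$ to lie in $I$, and it does not depend on the contents of this wire or of the switch. As in \eqref{eq:toggle}, the routine restores the switch and performs $o$ exactly if this condition and the literals of $S$ hold. In that case, the guard of cell $j-r$ and the value wire of cell $j$ lie in $I$, and so does everything between them. Moreover, the workspace is zero, so $C$ computes the correct answer.
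\end{proof}

\paragraph{The Fixed Point.}
Let $R(E,M,k)$ be the program with the same period as $P(E,M,k+1)$ that is
\begin{itemize}
\item empty if $M$ accepts within $k$ steps,
\item the single gate at position $0$ with operation $\signal$ and no literals if $M$ rejects within $k$ steps, and
\item equal to $P(E,M,k+1)$ otherwise.
\end{itemize}
This family is explicit, and so is $\bar R(E,M,k)$ by Proposition~\ref{prop:local}. Write $L$ for the period of the latter and $\gamma_0,\gamma_1,\dots$ for its gates, continued by idle gates.

Let $\Lambda$ be a machine that accepts $(E,M,k,\theta)$ followed by $r+1$ headers if and only if
\begin{itemize}
\item all headers have the same clock $p$,
\item their addresses are less than $L$ and consecutive modulo $L$, and
\item $\gamma_p$ has type $\theta$ and its position is congruent to the last address modulo $L$.
\end{itemize}
By explicitness, we can choose $\Lambda$ to run in time polynomial in $k$ on these inputs. Its definition is not circular, since $E$ is merely a part of its input.

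Now put $E=\Lambda$ and abbreviate $P_k=P(\Lambda,M,k)$ and $R_k=R(\Lambda,M,k)$. There is a constant $c$, independent of $M$, such that the following holds for all $k\geq k_0=|\Lambda|+|M|+c$. The inputs above have length at most $2^k$, the machine $\Lambda$ halts on them within $2^k$ steps, and the period and length of $\bar R_k$, which are $2^{O(k)}$, are at most $2^n=2^{k^2}$.

\begin{proposition}\label{prop:step}
Let $k\geq k_0$. If $R_k$ is silent, then so is $P_k$. If $R_k$ is loud, then so is $P_k$, and this is witnessed on an interval $[0,lN)$, where $N$ is the period of $P_k$ and $l\geq1$.
\end{proposition}

\begin{proof}
Consider an element of $\Omega_I$. Call a cell \emph{good} if it lies in $I$, its guard and workspace are zero, and its address is less than $L$. A \emph{segment} is a maximal sequence of adjacent good cells with equal clocks and with addresses that are consecutive modulo $L$.

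By Fact~\ref{fct:routine}, a run of $P_k$ changes only clocks, values of good cells and the signal. It increments the clocks of all cells in $I$, so it preserves the segments. A clock that lies only partly in $I$ is left unchanged if its least significant bit is missing, and is otherwise incremented modulo a smaller power of two. Thus all clocks are restored after $2^n$ runs.

Number the cells of a segment by an interval $J$, starting with the address of its first cell, and regard their values as an element of $\{0,1\}^J$. Let $p$ be their clock. By Fact~\ref{fct:routine} and the choice of $\Lambda$, a routine for $\theta$ acts at the cell $t\in J$ exactly if a translate of $\gamma_p$ has position $t$ and type $\theta$, the cells $t-r,\dots,t$ belong to $J$, and the literals of this translate are true. These positions $t$ are at least $L>2$ apart, so the order of the routines does not matter. Hence a run of $P_k$ executes $\gamma_p$, with its translates, on $\Omega_J$. The total change of the signal is the sum of the contributions of the segments.

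It follows that $2^n$ runs execute $\gamma_p,\dots,\gamma_{2^n-1},\gamma_0,\dots,\gamma_{p-1}$ on the segment. This is a conjugate of $\bar R_k$ by a program.

Suppose that $R_k$ is silent, with exponent $m$. Then so is $\bar R_k$. So are its conjugates by programs, because programs commute with complementing the signal. Hence $P_k^{2^nm}$ is the identity on every $\Omega_I$. Assume that $P_k^\nu(x,0)=(x,1)$. Then some segment contributes $1$ to the signal in these $\nu$ runs. Its clock is restored, so $2^n$ divides $\nu$, and its values are restored as well. This makes a conjugate of $\bar R_k$ loud, a contradiction.

Suppose that $R_k$ is loud. Then $\bar R_k^\nu(y,0)=(y,1)$ for some $J$, $y\in\{0,1\}^J$ and $\nu\geq1$. Starting at cell $0$, lay out a segment with clock $0$, the addresses $t\bmod L$ for $t\in J$, and the values $y$. Append at most two cells with guard $1$ to fill a whole number of periods. On this input, $P_k^{2^n\nu}$ restores all wires and complements the signal.
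\end{proof}

\begin{proposition}\label{prop:program}
From a Turing machine $M$, one can compute a program $P$, of some period $N$, that is silent if $M$ accepts and is loud on an interval $[0,lN)$ if $M$ rejects.
\end{proposition}

\begin{proof}
Take $P=P_{k_0}$. Suppose that $M$ halts, and let $k\geq k_0$ be least such that it halts within $k$ steps. Then $R_k$ is silent if $M$ accepts, and loud (on $I=\{0\}$) if $M$ rejects. We have $R_j=P_{j+1}$ for $k_0\leq j<k$. So the claim follows from Proposition~\ref{prop:step} by descending induction.
\end{proof}

\section{Markov Properties}\label{sec:main}

\subsection{An Automaton for a Program and Two Triangular Automata}

Fix a program $P$ of period $N$ and triangular automata $\mathcal L_0$ and $\mathcal L_1$ with disjoint state sets over a common alphabet $\Delta$. Let $A=\{0,1\}^N$ and identify $A^l$ with $\{0,1\}^{[0,lN)}$. Gates read only to the left of their position, so the action of $P$ on the wires is a transformation $t$ of $A^*$.

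Let $D\geq1$ be at least the length of $P$. A gate looks back at most one letter of $A$. Hence the $j$-th letter of $t\circ x$ can be computed by running $P$ on the letters $j-D,\dots,j$ of $x$ alone, omitting those that do not exist. The same holds for the contribution to the signal of the gates positioned in the $j$-th letter. The analogous statement for $t^{-1}$ follows by reversing $P$.

\begin{definition}
The automaton $\mathcal T=\mathcal T(P,\mathcal L_0,\mathcal L_1)$ has the alphabet
\[
\Sigma=(A\times A)\uplus(\{0,1\}\times\Delta).
\]
A letter $(a,a')\in A\times A$ consists of \emph{wires} $a$ and a \emph{target} $a'$. A \emph{closing letter} $(\sigma,d)$ consists of a \emph{signal} $\sigma$ and a \emph{datum} $d$. Besides an identity state, there are two kinds of states.
\begin{itemize}
\item A \emph{program state} is a pair $(w,\eta)$ with $w\in A^*$, $|w|\leq D$ and $\eta\in\F_2$. On $(a,a')$, it outputs $(b,a')$, where $b$ is the last letter of $t\circ wa$. It keeps the last (at most) $D$ letters of $wa$ and adds to $\eta$ the contribution of the last letter of $wa$ to the signal. On $(\sigma,d)$, it outputs $(\sigma+\eta,d)$ and moves to $p=(\varepsilon,0)$.
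\item Every state $\lambda$ of $\mathcal L_i$ is a state of $\mathcal T$. It copies letters $(a,a)$ and stays in $\lambda$. On $(i,d)$, it outputs $(i,\lambda\circ d)$ and moves to $\lambda\cdot d$. It copies any other letter and moves to the identity state.
\end{itemize}
\end{definition}

Every state permutes $\Sigma$. Cutting a word after each closing letter divides it into \emph{blocks} and a possibly empty remainder. The state $p$ applies $P$ to the wires and the signal of every block. Every other program state does the same from the second block on. Call a block \emph{$i$-open} if its wires equal its targets and its signal is $i$. A state $\lambda$ of $\mathcal L_i$ changes only the data. It acts on their sequence as $\lambda^{[n]}$, where $n$ is the number of consecutive $i$-open blocks at the beginning of the word. The \emph{control} of a word is what remains when all data are erased.

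\begin{proposition}\label{prop:finite}
If $P$ is silent, then $G=\G(\mathcal T)$ is finite.
\end{proposition}

\begin{proof}
We pass to subgroups of finite index that fix more and more of a word.

\emph{The wires.} The group $G$ acts on words from which signals and data have been erased. The states of $\mathcal L_0$ and $\mathcal L_1$ act trivially there. A program state $(w,\eta)$ acts as the section $t\cdot w$ before the first closing letter and as $t$ on every later stretch of wires. Since $t^m=1$ for some $m$, this action has finite image if the $t\cdot w$ generate a finite group.

Let $F_d$ be the finite group of transformations of $A^*$ that change only the first $d$ letters. The outputs of $t\cdot w$ and $t$ agree beyond position $D$, and $t^{-1}$ looks back at most $D$ letters. So $t^{-1}(t\cdot w)\in F_{2D}$. For the same reason, $t^{-1}F_d\,t\subseteq F_{d+D}$. As $t^m=1$, all conjugates of $F_{2D}$ by powers of $t$ lie in $F_{(m+2)D}$. They therefore generate a finite group normalized by $t$, and $\langle t,F_{2D}\rangle$ is finite. Thus the subgroup $G_1$ that fixes all wires has finite index in $G$.

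\emph{The signals.} The change that a state makes to a signal does not depend on any signal or datum. So, for every word and every block in it, the change of the signal is a homomorphism $G_1\to\Z/2$. By Fact~\ref{fct:kernels}, the subgroup $G_2$ that fixes the control of every word has finite index.

\emph{The first datum.} For each control with at least one block, $G_2$ acts on the first datum through a homomorphism to $\Sym(\Delta)$. By Fact~\ref{fct:kernels}, the common kernel $G_3$ has finite index.

\emph{The other data.} Fix a control with at least two blocks and fix the first datum. As states and their inverses are applied, the second block keeps its targets, and its wires and signal stay in one orbit of $P$. Since $P$ is not loud, the block cannot be $0$-open at one time and $1$-open at another. So there is an $i$ such that the states of $\mathcal L_{1-i}$ never change a datum other than the first.

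Let $\Pi$ be the partition for which $\mathcal L_i$ is triangular. The control and the first datum evolve independently of the later data. Therefore each factor in a product of states and their inverses acts on the later data either trivially or as a truncated section of a state of $\mathcal L_i$ or of its inverse. Hence every element of $G_3$ acts on the later data by a $\Pi$-triangular transformation. If we also fix their classes, $G_3$ acts on each single datum through a homomorphism to the symmetric group of its class, a subgroup of $\Sym(\Delta)$. Taken over all choices, these homomorphisms have trivial common kernel. So $G_3$ is finite by Fact~\ref{fct:kernels}.
\end{proof}

\begin{proposition}\label{prop:loud}
Let $P$ be loud on an interval $[0,lN)$. Then there are elements $\lambda^\circ\in\G(\mathcal T)$, one for each state $\lambda$ of $\mathcal L_0$ or $\mathcal L_1$, with the following properties. They preserve the control of every word. For every control, there are $n_0,n_1\geq0$ such that $\lambda^\circ$ acts on the data as $\lambda^{[n_i]}$ for all states $\lambda$ of $\mathcal L_i$. For every $m$, some control with $m$ blocks has $n_0=n_1=m$.
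\end{proposition}

\begin{proof}
Let $P^\nu(x,0)=(x,1)$ with $x\in A^l$. Put $\lambda^\circ=\lambda$ for $\lambda$ in $\mathcal L_0$ and $\lambda^\circ=p^{-\nu}\lambda p^\nu$ for $\lambda$ in $\mathcal L_1$. The state $p$ neither depends on the data nor changes them. So we may take for $n_0$ the number of initial $0$-open blocks, and for $n_1$ the number of initial $1$-open blocks after applying $p^\nu$. For the last claim, take $m$ blocks with wires $x$, targets $x$ and signal $0$.
\end{proof}

\subsection{The Adian--Rabin Theorem}

We can now put the three parts together.

\begin{theorem}\label{thm:main}
From an automaton $\mathcal H$ and a Turing machine $M$, one can compute an automaton $\mathcal T$ such that
\begin{enumerate}
\item $\G(\mathcal T)$ is finite if $M$ accepts, and
\item $\G(\mathcal H)$ embeds into $\G(\mathcal T)$ if $M$ rejects.
\end{enumerate}
Hence, for every automaton group $H$, a decidable set of automata that contains all automata generating finite groups also contains an automaton whose group has a subgroup isomorphic to $H$.
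\end{theorem}

\begin{proof}
Take $\mathcal L_0$, $\mathcal L_1$ and the words $W_q$ from Proposition~\ref{prop:two}, take $P$ from Proposition~\ref{prop:program}, and let $\mathcal T=\mathcal T(P,\mathcal L_0,\mathcal L_1)$. If $M$ accepts, then $\G(\mathcal T)$ is finite by Proposition~\ref{prop:finite}.

Suppose that $M$ rejects. Let $q^\circ\in\G(\mathcal T)$ arise from $W_q$ by replacing every $\lambda$ by the element $\lambda^\circ$ of Proposition~\ref{prop:loud}. It preserves every control and acts on the data as $\hat q^{\,[n]}$, where $n=\min(n_0,n_1)$ depends only on the control. Since $h\mapsto\hat h^{[n]}$ is a homomorphism for every $n$, the assignment $q\mapsto q^\circ$ extends to a homomorphism $\G(\mathcal H)\to\G(\mathcal T)$. It is injective because $h\mapsto\hat h$ is faithful and $n$ takes arbitrarily large values.

For the last statement, let $\mathcal H$ generate $H$. The machines $M$ for which $\mathcal T$ lies in the given set form a decidable set containing all accepting machines. By Fact~\ref{fct:inseparable}, one of them rejects.
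\end{proof}

\begin{corollary}\label{cor:markov}
Let $\mathcal P$ be an isomorphism-invariant property of groups. Suppose that there are automaton groups $G_+$ and $G_-$ such that $G_+\times F$ has $\mathcal P$ for every finite group $F$, and $G_-$ embeds into no automaton group with $\mathcal P$. Then the problem
\problem{an automaton $\mathcal T$}{does $\G(\mathcal T)$ have $\mathcal P$?}
is undecidable.
\end{corollary}

\begin{proof}
Otherwise, the automata $\mathcal T$ for which $G_+\times\G(\mathcal T)$ has $\mathcal P$ would form a decidable set contradicting Theorem~\ref{thm:main} for $H=G_-$.
\end{proof}

This applies to every Markov property of automaton groups that is invariant under commensurability. With trivial $G_+$, it applies to every subgroup-closed property that holds for all finite groups and fails for some automaton group. We list some instances.

\begin{corollary}
For each of the following properties, it is undecidable whether the group generated by a given automaton has it:
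\begin{enumerate}
\item being amenable, elementary amenable, virtually solvable, virtually nilpotent or virtually abelian, satisfying a non-trivial law, or having no non-abelian free subgroup;
\item being linear, or virtually torsion-free;
\item being hyperbolic, virtually free, or finite;
\item having the Haagerup property;
\item having a decidable order problem.
\end{enumerate}
\end{corollary}

\begin{proof}
Finite groups have all these properties, so we only need to name $G_-$. For (1), take the group generated by the two automata of Example~\ref{ex:free}. For (2), take Grigorchuk's group, which is an infinite torsion group and hence not linear by Schur's theorem. For (3), take $\Z^2$. For (4), take an automaton group containing the infinite Kazhdan group $\mathrm{SL}_3(\Z)$; one exists because $\mathrm{GL}_3(\Z)$ acts faithfully by finite-state transformations \cite{brunner}. For (5), take an automaton group with undecidable order problem \cite{gillibert2,bm}.
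\end{proof}

\subsection{Three Letters}

Nilpotency and solvability fail for some finite groups, so Corollary~\ref{cor:markov} does not cover them. If we only ask for a free subgroup in the rejecting case, we can control both the finite group and the alphabet.

\begin{theorem}\label{thm:three}
From a Turing machine $M$, one can compute an automaton over $\{0,1,\#\}$ whose group is a finite $2$-group if $M$ accepts and has a non-abelian free subgroup if $M$ rejects.
\end{theorem}

\begin{proof}
Let $\mathcal L_0$ and $\mathcal L_1$ be the automata of Example~\ref{ex:free}, take $P$ from Proposition~\ref{prop:program}, and let $\mathcal T=\mathcal T(P,\mathcal L_0,\mathcal L_1)$ and $G=\G(\mathcal T)$. If $M$ accepts, $G$ is finite by Proposition~\ref{prop:finite}. If $M$ rejects, restricting to the controls in the last claim of Proposition~\ref{prop:loud} maps a subgroup of $G$ onto the group generated by $\mathcal L_0$ and $\mathcal L_1$. A free subgroup of the latter lifts to $G$.

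It remains to recode $\mathcal T$. A letter in $A\times A$ is a string $u$ of $2N$ bits, which we encode as $\#u$. A closing letter is a string $u$ of three bits, with the signal first, which we encode as $\#\#u$. Every state of $\mathcal T$ permutes the strings of either kind in a prefix-preserving way. So it can be simulated bit by bit by an automaton $\mathcal T'$ whose states are an identity state and the pairs $(q,v)$ of a state $q$ of $\mathcal T$ and a proper prefix $v$ of a code word. On a letter that does not continue a code word, $\mathcal T'$ copies the letter and moves to the identity state. Either both bits continue a given prefix or neither does. Thus every state fixes $\#$ and permutes $\{0,1\}$, and $\G(\mathcal T')$ acts as a $2$-group on the words of each length.

The state $(q,\varepsilon)$ simulates $q$ on the longest prefix of the input that is a prefix of a concatenation of code words, and it copies the rest. The length of this prefix depends only on the positions of $\#$, which never change. Hence $q\mapsto(q,\varepsilon)$ embeds $G$ into $\G(\mathcal T')$. This settles the rejecting case.

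Finally, let $G$ be finite and let $d$ be the maximal length of a code word. In a concatenation of code words, a bit is followed by $\#$ exactly at the boundaries. If the first $d+1$ letters of an input contain no bit followed by $\#$, every state has reached the identity state after reading them. Otherwise, cut the input just before the first such $\#$. Every state either arrives at the cut in some $(q,\varepsilon)$ or copies everything after it. The position of the cut is the same throughout the orbit, so the part after it stays in one orbit of the embedded copy of $G$. In both cases, the orbit of the input has at most $2^{d+1}|G|$ elements. By Fact~\ref{fct:kernels}, $\G(\mathcal T')$ is finite, and thus a finite $2$-group.
\end{proof}

Together with Fact~\ref{fct:inseparable}, this gives our last result.

\begin{corollary}
Let $\mathcal P$ hold for all finite $2$-groups and for no group with a non-abelian free subgroup. Then the problem
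\problem{an automaton $\mathcal T$ over a three-letter alphabet}{does $\G(\mathcal T)$ have $\mathcal P$?}
is undecidable. In particular, this holds for being nilpotent, polycyclic, solvable or amenable.
\end{corollary}

\end{document}
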